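\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\RHom}{RHom}
\newcommand\F{\mathbb F}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\C{\mathbb C}
\newcommand\A{\mathbb A}
\newcommand\J{\mathbb J}
\newcommand\sG{\mathsf G}
\newcommand\sB{\mathsf B}
\newcommand\sT{\mathsf T}
\newcommand\sU{\mathsf U}
\newcommand\sP{\mathsf P}
\newcommand\sL{\mathsf L}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cI{\mathcal I}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
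\newcommand\cP{\mathcal P}
\newcommand\cT{\mathcal T}
\newcommand\bs{\mathbf s}
\newcommand\vp{\varpi}
\newcommand\ep{\varepsilon}
\newcommand\uH{\underline H}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\numberwithin{equation}{section}

\begin{document}
\title{Integral Homology of Basic Affine Deligne-Lusztig Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Arithmetic applications of basic loci of Shimura varieties often require homology with integral coefficients, and have relied on the few cases with an explicit description by Deligne-Lusztig varieties.
We prove that the $\ell$-adic homology of the basic affine Deligne-Lusztig variety is torsion-free for every unramified group, every minuscule cocharacter and every prime $\ell\neq p$.
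The main step is to show that the smooth compactifications of all classical Deligne-Lusztig varieties have torsion-free cohomology.
\end{abstract}

\section{Introduction}
\label{introduction}
Affine Deligne-Lusztig varieties \cite{Rap05} are the group-theoretic form of reduced Rapoport-Zink spaces, and the basic ones uniformize the basic loci of Shimura varieties \cite{RZ96}.
Much of our knowledge of these loci comes from relating them to classical Deligne-Lusztig varieties.

We fix a non-archimedean local field $F$, with uniformizer $\vp$ and residue field $\F_q$ of characteristic $p$.
Its completed maximal unramified extension is denoted by $L$, with ring of integers $\cO$ and Frobenius $\sigma$.
For a connected reductive group $G$ over $\cO_F$, a dominant cocharacter $\mu$ and $b\in G(L)$, put
$$X_\mu(b)=\{g\in G(L)/G(\cO)\mid g^{-1}b\sigma(g)\in G(\cO)\vp^\mu G(\cO)\}.$$
The $\sigma$-centralizer $\J$ of $b$ acts on it.
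If $\mu$ is minuscule, then $X_\mu(b)$ is an increasing union of projective varieties (up to perfection).
Its homology $H_i(X_\mu(b),\Z_\ell)$, the colimit of their homology groups, is a smooth representation of $\J$.

Suppose that $b$ is basic.
Following the work of Vollaard and Wedhorn \cite{VW11}, G\"ortz, He and Nie \cite{GH15,GHN19} determined when $X_\mu(b)$ is naturally a union of Deligne-Lusztig varieties.
Shimada \cite{Shi24} treated the pairs $(\GL_n,\mu)$ of positive Coxeter type, where products with affine spaces appear, and Schremmer and Viehmann \cite{SV25} studied the pairs of depth less than $2$.
Such descriptions give access to cohomology.
For example, Muller \cite{Mul21} computed the rational cohomology of the closed strata of \cite{VW11}, and the integral cohomology of similar strata is an input for arithmetic level raising \cite{LTXZZ}.
However, the lists obtained in this way are short.
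They omit the Siegel case of large genus and the unitary case of general signature.
For general $(G,\mu)$, the top homology is understood through the irreducible components \cite{XZ17,ZZ20,Nie22}, and there is a categorical approach to all degrees \cite{Zhu25}.

Our first theorem holds for all $G$ and needs no explicit description.

\begin{thm}[See \S\ref{affine proof}]
\label{thmA}
Let $b$ be basic and let $\ell\ne p$ be a prime.
Then $H_i(X,\Z_\ell)$ is torsion-free for all $i$ in each of the following cases.
\begin{enumerate}[(i)]
\item $X=X_\mu(b)$ with $\mu$ minuscule.
\item $X=\bigcup_{y\le w}X_y(b)$ in the affine flag variety, where the Schubert variety of $w$ is smooth.
\item $X=X(\bs,b)$ is the Demazure variety of \S\ref{varieties}, for any word $\bs$ in the simple affine reflections.
\end{enumerate}
\end{thm}

By \cite[\S3]{Zhu17}, case (i) contains the reduced basic Rapoport-Zink spaces of Hodge type at hyperspecial level.
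In particular it covers every genus and every signature.
The theorem says that $H_i(X,\F_\ell)$ is the reduction of a lattice in $H_i(X,\Q_\ell)$.

Theorem \ref{thmA} is deduced from a statement about finite groups.
Deligne and Lusztig \cite[9.10]{DL76} compactified their variety $X_w$ by a smooth projective variety $X(\bs)$, where $\bs$ is a reduced word for $w$.
The definition makes sense for every word.

\begin{thm}[See \S\ref{finite proof}]
\label{thmB}
Let $\sG$ be a connected reductive group over $\F_q$, let $\bs$ be a word in its simple reflections, and let $\ell\neq p$ be a prime.
Then $H^i(X(\bs),\Z_\ell)$ is torsion-free for all $i$.
The same holds for the closure of $X_w$ whenever the Schubert variety of $w$ is smooth.
\end{thm}

Exceptional groups, bad characteristic and $\ell=2$ are allowed.
Lusztig \cite[Chapters 3, 4]{Lus84} determined the characters of the individual rational cohomology groups.
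Hence Theorem \ref{thmB} determines the Brauer character of each $H^i(X(\bs),\F_\ell)$.

The closest earlier work concerns Coxeter elements.
Bonnaf\'e and Rouquier \cite{BR06}, Dudas \cite{Dud14}, and Dudas and Rouquier \cite{DR14} studied the integral cohomology of the open Coxeter variety, and proved torsion-freeness when the order of $q$ modulo $\ell$ is the Coxeter number.
See \cite{Dud17} for a survey, and \cite{Mul26} for recent work on the compactified Coxeter variety.
We take from \cite{Dud14} the first step of our induction: the torsion in a minimal counterexample is cuspidal.
We also use the theorem of Eteve \cite{Ete24} and Zhu \cite{Zhu25} that tilting sheaves give projective modules.
We include a proof of the explicit form of it that we need.

The new part of the argument is as follows.
The length of the torsion defines a twisted trace on the Hecke algebra.
In a minimal counterexample, it specializes to a function on the Weyl group $W$ supported on elliptic elements.
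A cuspidal module in the torsion gives a second function of this kind.
We show that every such function is detected by a parabolic subgroup of $W$ which is large in a suitable sense (Proposition \ref{detect}).
Applying this twice, we reduce to Whittaker sheaves for a large subset $K$ on the partial flag variety of a large subset $J$.
These sheaves form a semisimple category in characteristic $0$, and this forces the relevant spectral sequences to degenerate integrally.

For exceptional $W$, the proof of Proposition \ref{detect} uses published character tables.
We make no assertion about open Deligne-Lusztig varieties, or about $X_\mu(b)$ for non-minuscule $\mu$.
The global basic locus is a union of quotients of $X_\mu(b)$ by discrete groups, and the homology of these groups may contribute torsion.

Here is the plan of the paper.
In \S\ref{preliminaries} we collect the reduction steps and state Proposition \ref{detect}.
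In \S\ref{Whittaker} we study Whittaker sheaves, and in \S\ref{torsion} we prove both theorems.
The case-by-case proof of Proposition \ref{detect} occupies \S\ref{classical} and \S\ref{exceptional}.

\section{Preliminaries}
\label{preliminaries}
We work over $\overline{\F}_q$ and do not distinguish a variety from its perfection.

\subsection{Notation}
Let $E/\Q_\ell$ be a finite extension containing the $p$-th roots of unity, with ring of integers $\Lambda$ and residue field $k$.
It suffices to prove the theorems with coefficients in $\Lambda$, which we usually omit.
All functors on sheaves are derived.
For $Y$ locally of finite type, $H_i(Y)$ is the colimit of the Borel-Moore homology of the closed subschemes of finite type.
We call a complex of $\Lambda$-modules {\it torsion-free} if its cohomology is.

\begin{lemm}
\label{degenerate}
Let $C$ be a complex with a finite filtration whose graded pieces are torsion-free.
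If the associated spectral sequence degenerates at its first page after tensoring with $E$, then $C$ is torsion-free.
\end{lemm}
\begin{proof}
A map between torsion-free modules which vanishes over $E$ is zero.
So all differentials vanish.
\end{proof}

Let $\sG$ be a connected reductive group over $\F_q$, with Frobenius endomorphism $\sigma$.
Set $\Gamma=\sG^\sigma$ and $\lambda(g)=g^{-1}\sigma(g)$.
Choose a $\sigma$-stable Borel subgroup $\sB=\sT\sU$ with $\sT$ also $\sigma$-stable, and let $(W,S)$ be the Weyl group.
The length of $w$ is $|w|$.
For $J\subseteq S$ we have the subgroup $W_J$, its longest element $w_J$, the parabolic subgroup $\sP_J$ and the projection $\pi_J\colon\cB=\sG/\sB\to\cP_J=\sG/\sP_J$.
Set $w_0=w_S$ and $c_J=\sum_{w\in W_J}w\in\Z W$.
We identify $s\in S$ with $\{s\}$.

\subsection{Deligne-Lusztig Varieties}
\label{varieties}
Let $\inv$ denote relative position, and let $X_w=\{x\in\cB\mid\inv(x,\sigma x)=w\}$.
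A {\it gallery} of type $\mathbf J=(J_1,\dots,J_m)$ is a sequence $(x_0,\dots,x_m)$ in $\cB$ with $\pi_{J_i}(x_{i-1})=\pi_{J_i}(x_i)$ for all $i$.
The galleries with $x_m=\sigma x_0$ form a smooth projective variety $X(\mathbf J)$.
Dropping $x_0$ and appending $\sigma x_1$ gives a universal homeomorphism
\begin{equation}
\label{rotation}
X(J_1,\dots,J_m)\to X(J_2,\dots,J_m,\sigma J_1).
\end{equation}

In the affine case, let $\cI\subset G(L)$ be the standard Iwahori subgroup and $\cF l=G(L)/\cI$.
We may assume that the basic element $b$ represents an element $\tau$ of length $0$ in the Iwahori-Weyl group.
Then $\sigma_b=\Ad(b)\circ\sigma$ preserves $\cI$, its group of fixed points is $\J$, and
$$X_{w\tau}(b)=\{x\in\cF l\mid\inv(x,\sigma_bx)=w\}.$$
For a word $\bs$ in the simple affine reflections, $X(\bs,b)$ denotes the space of galleries of type $\bs$ in $\cF l$ with $x_m=\sigma_bx_0$.

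\subsection{Deligne-Lusztig Reduction Method}
The reduction method (\cite[Theorem 1.6]{DL76}, \cite[Corollary 2.5.3]{GH10}) applies equivariantly to both $X_w$ and $X_w(b)$.
If $|sw\sigma(s)|=|w|$, the varieties for $w$ and $sw\sigma(s)$ are universally homeomorphic.
If $|sw\sigma(s)|=|w|-2$, the variety for $w$ has two strata.
One is an $\A^1$-bundle over the variety for $sw\sigma(s)$.
The other is the complement of a section in an $\A^1$-bundle over the variety for $sw$.
By \cite{GKP00,HN14}, these steps lead to elements of minimal length in their $\sigma$-conjugacy classes.

\begin{lemm}
\label{vanishing}
We have $H^i_c(X_w,k)=0$ for $i<|w|$, and $H^i(X_w,k)=0$ for $i>|w|$.
\end{lemm}
\begin{proof}
The two assertions are Poincar\'e dual, and the first is preserved by the reduction steps.
For $w$ of minimal length, $X_w$ is affine \cite{BR08}, so Artin vanishing applies.
\end{proof}

A smooth $\Lambda\J$-module has {\it depth zero} if it is generated by vectors fixed by pro-$p$ radicals of parahoric subgroups.
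Such modules form a direct factor of the category of smooth modules \cite[Appendix]{Dat09}.
In particular, they are closed under subquotients and extensions.

\begin{lemm}
\label{depth}
The modules $H_i(X(\bs,b))$ have depth zero.
\end{lemm}
\begin{proof}
Fixing all $\inv(x_0,x_j)$ stratifies $X(\bs,b)$ into finitely many iterated $\A^1$-bundles over varieties $X_w(b)$.
By the localization sequence and the reduction method, it suffices to treat $X_w(b)$ with $w$ of minimal length.
If non-empty, this is equivariantly universally homeomorphic to a disjoint union of $\J$-translates of a Deligne-Lusztig variety in $P/\cI$, for a $\sigma_b$-stable standard parahoric subgroup $P$ (\cite[Theorems 3.5, 4.8]{He14}, \cite[Proposition 2.2.1]{GH15}).
The pro-unipotent radical of $P$ acts trivially on $P/\cI$.
\end{proof}

\subsection{Harish-Chandra Restriction}
Let $(\cF,\phi,X)$ be either $(\cB,\sigma,X(\bs))$ or $(\cF l,\sigma_b,X(\bs,b))$.
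Let $P$ be a $\phi$-stable standard parabolic (resp.\ parahoric) subgroup, with (pro-)unipotent radical $P^+$ and reductive quotient $\sL$.
Let $Z\subseteq X$ be the locus where $x_0$ lies in a given closed finite union of $P$-orbits.

\begin{prop}
\label{restriction}
If Theorem \ref{thmB} holds for $(\sL,\phi)$, then $H^*(Z)^{(P^+)^\phi}$ is torsion-free.
\end{prop}
\begin{proof}
Every $P$-orbit $O\subseteq\cF$ has a projection $\rho$ to the flag variety $\cB_\sL$ of $\sL$.
Its fibers are the $P^+$-orbits, and they are affine spaces.
These projections commute with $\phi$.
For a simple reflection $s$, one of two things happens to the lines of type $s$ meeting $O$.
Either they lie in $O$ and map isomorphically to the lines of some type $s'$ in $\cB_\sL$, or they are contracted by $\rho$ and meet two orbits, in a point and an affine line respectively.

Stratify $Z$ by the orbits $O_0,\dots,O_m=\phi(O_0)$ of $x_0,\dots,x_m$, and let $Z'$ be a non-empty stratum.
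Let $Y$ be the variety of galleries of type $\bs$ in $\prod O_i$ with $\rho(x_m)=\phi\rho(x_0)$.
By the previous paragraph, $Y$ is an iterated affine space bundle over a variety $X_\sL(\bs')$ for $\sL$.

The group $P^+$ acts on the finitely many orbits involved through a finite-dimensional quotient $N$, with connected $\phi$-stable kernel.
Its stabilizers are connected.
Hence
$$Y'=\{((x_i),n)\in Y\times N\mid x_m=n\phi(x_0)\}$$
is smooth over $Y$, and the fibers are affine spaces.
By Lang's theorem,
$$Z'\times N\to Y',\qquad((x_i),u)\mapsto((u^{-1}x_i),u^{-1}\phi(u))$$
is a torsor under the $p$-group $N^\phi$.
It follows that $H^i_c(Z')^{N^\phi}\cong H^{i-2d}(X_\sL(\bs'))(-d)$ for some $d$.
This module is torsion-free by assumption, and it is pure of weight $i$.
So the spectral sequence of the stratification degenerates over $E$ on invariants, and Lemma \ref{degenerate} applies.
\end{proof}

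\subsection{Elliptic Functions and Large Subsets}
A function $f\colon W\to\C$ is {\it elliptic} if it is invariant under $\sigma$-conjugation and vanishes on $W_I$ for every $\sigma$-stable $I\subsetneq S$.
We extend $f$ linearly to $\C W$.
For $\chi\in\Irr W$, set
$$\omega(\chi)=\sum_{r\ \text{reflection}}\frac{\chi(r)}{\chi(1)},$$
so that $\omega(\chi\otimes\sgn)=-\omega(\chi)$.
We call $J\subseteq S$ {\it large} if $\omega(\chi)\geq0$ for every constituent $\chi$ of $\Ind_{W_J}^W1$.
A large subset need not be $\sigma$-stable, but its image under $\sigma$ is large.

\begin{prop}
\label{detect}
Assume that $W$ is irreducible, and let $f\neq0$ be elliptic.
Then there exist a large subset $J$ and $s_1,\dots,s_m\in S$ such that
$$f\bigl(c_J(1+s_1)\cdots(1+s_m)\bigr)\ne0.$$
\end{prop}

The proof, in \S\ref{classical} and \S\ref{exceptional}, is independent of the rest of the paper.

\section{Whittaker Sheaves}
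\label{Whittaker}
We write $*$ for convolution with compact supports on $\sG$, and for its action on complexes on a $\sG$-variety.
On $\cB$ we have the standard and costandard perverse sheaves $\Delta_w,\nabla_w$, and $\delta=\Delta_1$.
Right convolution with a $\sB$-equivariant complex is denoted by $\star$.
It commutes with $*$.

\subsection{Standard Objects}
\label{standard}
The material of this subsection is known, see \cite[\S4.4]{BY13} and \cite{AR16}.

For $K\subseteq S$, put $N_K=w_K\sU w_K^{-1}$.
Choose a homomorphism $N_K\to\mathbb G_a$ which is an isomorphism on the root subgroups for $-\alpha$, $\alpha\in K$, and is trivial on the other root subgroups.
Let $\cL$ be the pullback of a non-trivial Artin-Schreier sheaf, and let $\ep_K$ be its extension by zero to $\sG$.
Thus $\ep=\ep_\emptyset$ is the constant sheaf on $\sU$.
Up to shift we have $\ep_K*\ep_K\cong\ep_K$.
The sheaf $\sigma_*\ep_K$ is a possible choice of $\ep_{\sigma K}$.

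An $N_K$-orbit $O\subseteq\cP_J$ is {\it relevant} if $\cL$ is trivial on its stabilizers.
It then carries an $(N_K,\cL)$-equivariant local system $\cL_O$ of rank one.
Let $\Delta_O$ be the extension by zero of $\cL_O[\dim O]$.
Equivariant complexes vanish on the other orbits.
Each $\sP_K$-orbit is an affine space bundle over a partial flag variety of the Levi subgroup of $\sP_K$.
It contains a relevant orbit only if this is the full flag variety $\sP_K/\sB$.
In that case there is exactly one, the preimage of the open orbit $\Omega=N_K\sB/\sB$.

Call an equivariant complex {\it even} if it is an iterated extension of objects $\Delta_O[-\dim O+2i]$, $i\in\Z$.
Its stalks are then torsion-free.
The functors $\pi_J^*$ and $\pi_{J*}$ preserve even complexes, because $\pi_J$ maps each orbit onto an orbit with affine spaces as fibers.

Set $\Xi=\Delta_\Omega$.
It is clean, i.e., equal to the $*$-extension, since the boundary of $\Omega$ contains no relevant orbit.
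For the same kind of reason, $\pi_{s*}\Xi=0$ for $s\in K$.
Hence
\begin{equation}
\label{absorb}
\Xi\star\Delta_x\cong\Xi\cong\Xi\star\nabla_x\qquad(x\in W_K).
\end{equation}

\begin{lemm}
\label{average}
Set $c=|w_K|-2\dim\sU$.
Let $C\subseteq\cP_J$ be a $\sU$-orbit.
Then $\ep_K*\Delta_C\cong\Delta_O[c]$ if $\sP_KC$ contains a relevant orbit $O$, and $\ep_K*\Delta_C=0$ otherwise.
Conversely, $\ep*\Delta_O$ is an iterated extension of the $\Delta_C[c]$ with $C\subseteq\sP_KO$, each occurring once.
\end{lemm}
\begin{proof}
Let $C_x\subseteq\cB$ be the Schubert cell of $x\in W_K$.
The stalk of \eqref{absorb} at the base point gives $R\Gamma_c(C_x\cap\Omega,\cL_\Omega)\cong\Lambda[-|x|]$, and likewise for $\cL^{-1}$.
Pulling back along the affine space bundle above, we obtain
$$R\Gamma_c(C\cap O,\cL_O^{\pm1})\cong\Lambda[|w_K|-\dim C-\dim O]\qquad(C\subseteq\sP_KO).$$
The stalk of $\ep_K*\Delta_C$ on $O$ is this complex shifted by $\dim C-2(\dim\sU-\dim O)$.
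The stalk of $\ep*\Delta_O$ on $C$ is obtained by exchanging $C$ and $O$.
All other stalks vanish.
\end{proof}

For a sequence $\mathbf K=(K_1,\dots,K_r)$ of subsets of $S$, set
$$\cA_{\mathbf K}=\ep*\ep_{K_1}*\ep*\cdots*\ep_{K_r}*\ep,\qquad c_{K_1}\cdots c_{K_r}=\sum_wa_ww.$$

\begin{lemm}
\label{tilting}
A shift of $\cA_{\mathbf K}*\delta$ is an iterated extension of the $\Delta_w$, with multiplicities $a_w$.
The same shift is an iterated extension of the $\nabla_w$.
\end{lemm}
\begin{proof}
Consider the functor $\ep*\ep_K*(-)[-2c]$.
By Lemma \ref{average}, it sends $\Delta_y$ to an extension of the $\Delta_{xy}$, $x\in W_K$.
This proves the first assertion.
It sends $\delta$ to $\Theta=\ep*\Xi[-c]$, which satisfies the analogue of \eqref{absorb}.
Applying the equivalence $\star\,\Delta_{x^{-1}w_K}$, we get $\RHom(\Delta_x,\Theta)\cong\RHom(\Delta_{w_K},\Theta)\cong\Lambda$ for $x\in W_K$.
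So $\Theta$ is an extension of the $\nabla_x$, $x\in W_K$.
If $z$ is the minimal element of $W_Ky$, the functor sends $\nabla_y$ to $\Theta\star\nabla_y\cong\Theta\star\nabla_z$.
This is an extension of the $\nabla_{xz}$.
\end{proof}

\subsection{Cleanness}
The following is the geometric form of the semisimplicity of certain singular blocks of parabolic category $\cO$.
It is the reason for the definition of large subsets.

\begin{prop}
\label{clean}
If $J$ and $K$ are large, then $\Delta_O\otimes E$ is clean for every relevant $N_K$-orbit $O\subseteq\cP_J$.
\end{prop}
\begin{proof}
We use the Hecke algebra over $\Z[v^{\pm1}]$ as in \cite{Soe97}, with standard basis $H_w$ and Kazhdan-Lusztig basis $\uH_w$.
Let $\cM$ be the right module induced from the sign character $H_s\mapsto-v$ of the subalgebra for $K$.
Give it the symmetric bilinear form for which the elements $1\otimes H_y$, with $y$ minimal in $W_Ky$, are an orthonormal basis.
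Each $H_s$ is self-adjoint, and hence so is $H_{w_0}$.

The central element $H_{w_0}^2$ acts by $v^{-2\omega(\chi)}$ on the simple module attached to $\chi$ \cite[Theorem 9.2.2]{GP00}.
If $\chi$ contributes to $\cM\uH_{w_J}$, then $\chi$ occurs in $\Ind_{W_J}^W1$ and $\chi\otimes\sgn$ occurs in $\Ind_{W_K}^W1$.
So $\omega(\chi)=0$.
Therefore $H_{w_0}^2$ acts trivially on $\cM\uH_{w_J}$.

Relevant orbits correspond to the minimal representatives $z$ of the double cosets $W_KzW_J$ with $W_K\cap zW_Jz^{-1}=1$.
The elements $m_z=1\otimes H_z\uH_{w_J}$ form an orthogonal basis of $\cM\uH_{w_J}$.
The bar involution is unitriangular in this basis.
Put $J^*=w_0Jw_0$.
Since $\overline{H_z}=H_{zw_0}H_{w_0}^{-1}$, we have
$$\overline{m_z}H_{w_0}=1\otimes H_{zw_0}\uH_{w_{J^*}}.$$
These elements are supported on distinct $(W_K,W_{J^*})$-double cosets.
Thus for $z\ne z'$,
$$(\overline{m_z},\overline{m_{z'}})=(\overline{m_z}H_{w_0}^2,\overline{m_{z'}})=(\overline{m_z}H_{w_0},\overline{m_{z'}}H_{w_0})=0.$$
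Two orthogonal bases related by a unitriangular matrix are equal.
So $\overline{m_z}=m_z$, and hence $m_z=1\otimes\uH_{zw_J}$ by \cite[Theorem 3.1, Proposition 3.4]{Soe97}.

The coefficients of $1\otimes\uH_w$ are the graded dimensions of the stalks of $\Xi\star\mathrm{IC}_w$ over $E$.
Indeed, on stalks of even complexes, $\pi_s^*\pi_{s*}[1]$ acts as multiplication by $\uH_s$, and the claim follows from the decomposition of Bott-Samelson sheaves.
Consequently $\Xi\star\mathrm{IC}_{zw_J}$ is a shift of $\pi_J^*\Delta_O\otimes E$, where $O$ is the orbit of $z$.
As $\Xi$ is clean, its Verdier dual is the same object for $\cL^{-1}$.
So the dual of $\Delta_O\otimes E$ is also an extension by zero.
\end{proof}

\subsection{Projective Modules}
For a complex $\cF$ on $\sG$, set $Q(\cF)=R\Gamma_c(\sG,\lambda^*\cF)$.
This is a perfect complex of $\Lambda\Gamma$-modules, since $\Gamma$ acts freely on $\sG$.
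If $\lambda(g)=x_1x_2$, then $\lambda(gx_1)=x_2\sigma(x_1)$.
This substitution gives
\begin{equation}
\label{cyclic}
Q(\cF_1*\cF_2)\cong Q(\cF_2*\sigma_*\cF_1).
\end{equation}

Let $e\in\Lambda\Gamma$ be the sum of the idempotents of the unipotent $\ell$-blocks \cite{BM89}.
Let $Y_w\to X_w$ be the usual $\sT^{w\sigma}$-torsor.
By \cite[\S9]{BR03}, $e$ acts on $H^*_c(Y_w,k)$ as the projection to the invariants of the prime-to-$\ell$ part of $\sT^{w\sigma}$, and it acts as the identity on $H^*_c(X_w)$.
Hence it acts as the identity on $H^*(X(\mathbf J))$.
Let $\hat R_w$ be the sum of the Deligne-Lusztig characters $R_w(\theta)$ over all $\theta$ of $\ell$-power order.
It is a virtual projective character.

The next proposition is a form of the theorem of Eteve \cite{Ete24} and Zhu \cite{Zhu25}.

\begin{prop}
\label{projective}
The complex $eQ(\cA_{\mathbf K})$ is a shift of a projective module $P_{\mathbf K}$, whose character is $\pm\sum_w(-1)^{|w|}a_w\hat R_w$.
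\end{prop}
\begin{proof}
Since $k\Gamma$ is self-injective, a perfect complex whose reduction has cohomology in one degree is a shift of a projective module.
So we may use coefficients in $k$.
Write $\cA=\cA_{\mathbf K}\otimes^L k$.
Pull back $\cA$ along $\sG\times\sT\to\sG$, $(g,t)\mapsto\lambda(g)t^{-1}$, and let $\cC$ be the $!$-pushforward to $\sT$.
The stalk of $\cC$ at $1$ is $Q(\cA)$.

Define $\rho_w\colon\sB w\sB\to\sT$ by $u\dot wtu'\mapsto t$.
By $\sU\times\sU$-equivariance, the restriction of $\cA$ to $\sB w\sB$ is $\rho_w^*\cA_w$ for a complex $\cA_w$ on $\sT$.
The Bruhat decomposition filters $\cC$.
The piece for $w$ is the convolution on $\sT$ of $\mathcal R_w=(\rho_w\lambda)_!k$ with the pullback of $\cA_w$ under inversion.
The cohomology sheaves of $\mathcal R_w$ are, up to an even shift, the local systems attached to the $\sT^{w\sigma}$-modules $H^i_c(Y_w,k)$ by the Lang covering of $\sT$.
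So those of $e\mathcal R_w$ have $\Gamma$-stable filtrations with constant quotients.
The convolution of a constant sheaf with any complex is constant.
We conclude that the cohomology sheaves of $e\cC$ are iterated extensions of constant sheaves, and that the Brauer character of $eQ(\cA)$ is $\sum_w\chi_c(\sT,\cA_w)\hat R_w$.
By Lemma \ref{tilting}, $\chi_c(\sT,\cA_w)=\pm(-1)^{|w|}a_w$ with a sign independent of $w$.

Let $n=\dim\sT$.
If a non-zero local system on $\sT$ is an iterated extension of constant sheaves, then its compactly supported cohomology lies in degrees $n,\dots,2n$ and is non-zero at both ends.
Let $i_0\le i_1$ be the extreme degrees of the cohomology sheaves of $e\cC$.
Then $R\Gamma_c(\sT,e\cC)$ is non-zero in degrees $i_0+n$ and $i_1+2n$.

On the other hand, let $\pi\colon\sG\to\cB$ be the projection.
Up to shift, $R\Gamma_c(\sT,\cC)$ is $Q(\pi^*(\cA*\delta))$.
The complex $\pi_!k[2\dim\sU]$ has constant cohomology sheaves in degrees $n,\dots,2n$.
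By Lemma \ref{tilting} and smooth base change for $\lambda$, a shift of $R\Gamma_c(\sT,\cC)$ is therefore an iterated extension of complexes $R\Gamma_c(X_w,k)[|w|-i]$, and also of complexes $R\Gamma(X_w,k)[|w|-i]$, with $n\le i\le2n$.
By Lemma \ref{vanishing}, this shift lies in degrees $n,\dots,2n$.
Hence $i_0=i_1$.
\end{proof}

\begin{coro}
\label{cuspidal}
Assume that $W$ is irreducible.
Let $M$ be a simple cuspidal $k\Gamma$-module with $eM=M$.
Then $P_{\mathbf K}\otimes_{\Lambda\Gamma}M\ne0$ for some $\mathbf K$ whose first term is large.
\end{coro}
\begin{proof}
For a projective module $P$ put $\langle P,M\rangle=\dim_kP\otimes_{\Lambda\Gamma}M$, and extend this linearly.
Set $f(w)=(-1)^{|w|}\langle\hat R_w,M\rangle$.
If $w\in W_I$ with $I\subsetneq S$ $\sigma$-stable, then $\hat R_w$ is Harish-Chandra induced from a virtual projective character, so $f(w)=0$.
Thus $f$ is elliptic.
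The character of $e\Lambda\Gamma$ is a linear combination of the $\hat R_w$ by \cite[7.5]{DL76}, so $f\ne0$.
Now combine Propositions \ref{detect} and \ref{projective}.
\end{proof}

\section{Torsion-Freeness}
\label{torsion}

\subsection{The Pairing with Projective Modules}
\begin{prop}
\label{pairing}
Let $J$ and $K$ be large.
Then for every word $\bs$ and every $\mathbf K=(K,K_2,\dots,K_r)$, the module $P_{\mathbf K}\otimes_{\Lambda\Gamma}H^*(X(J,\bs))$ is torsion-free.
\end{prop}
\begin{proof}
We first rewrite the two factors.
Let $\cA'=\cA_{(K_2,\dots,K_r)}$ and $\ep'=\sigma_*\ep_K$, and set
$$\cT=\ep_K*\cA'*\ep'.$$
By \eqref{cyclic}, we have up to shifts
$$Q(\cA_{\mathbf K})\cong Q(\ep_K*\cA'*\ep)\cong Q(\ep_K*\ep_K*\cA')\cong Q(\cT).$$
Map the variety of all galleries of type $\bs$ to $\cP_J\times\cP_{\sigma J}$ by $(\pi_J(x_0),\pi_{\sigma J}(x_m))$.
Let $\cE$ be the pushforward of the constant sheaf; it is $\sG$-equivariant.
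Forgetting the first flag is a universal homeomorphism from $X(J,\bs)$ onto the preimage of the graph of $\sigma$.
Hence $R\Gamma(X(J,\bs))\cong R\Gamma(\cP_J,(1,\sigma)^*\cE)$.

Let $\cN$ be the complex on $\cP_J\times\cP_{\sigma J}$ defined, as a $!$-pushforward, by
$$\cN(y,y')=R\Gamma_c\bigl(x\in\sG,\ \cT(x)\otimes^L\cE(y,xy')\bigr).$$
The map $(g,y)\mapsto(\lambda(g),g^{-1}y)$ from $\sG\times\cP_J$ to itself is a $\Gamma$-torsor.
Using it and the equivariance of $\cE$, we get
\begin{equation}
\label{trace}
Q(\cT)\otimes^L_{\Lambda\Gamma}R\Gamma(X(J,\bs))\cong R\Gamma(\cP_J,(1,\sigma)^*\cN).
\end{equation}
The module in the statement is a direct summand of the cohomology of \eqref{trace}.
So it suffices to show that \eqref{trace} is torsion-free.

We claim that the stalks of $\cN$ are torsion-free.
Fix $y'$.
Then
$$\cN(-,y')\cong\ep_K*\cA'*\cG,\qquad\cG=\ep'*\cE(-,y').$$
The complex $\cG$ is obtained from the even complex $\ep'*\Lambda_{\{y'\}}$ by applying $\pi_{\sigma J}^*$, some functors $\pi_s^*\pi_{s*}$, and $\pi_{J*}$.
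So it is even.
The $N_{\sigma K}$-orbits $O\subseteq\cP_J$ therefore filter $\cG$ with pieces $\Delta_O\otimes V_O$, where each $V_O$ is a torsion-free complex.
By Proposition \ref{clean} for $J$ and $\sigma K$, this filtration splits over $E$.
By repeated use of Lemma \ref{average}, a shift of $\ep_K*\cA'*\Delta_O$ is an iterated extension of objects $\Delta_{O'}$.
Thus each of its stalks is a free module in a single degree.
The claim follows from Lemma \ref{degenerate}.

The complex $\cN$ is equivariant for $N_K\times N_{\sigma K}$ with respect to $\cL\boxtimes\sigma_*\cL^{-1}$.
The two characters cancel on the graph of $\sigma$, so $(1,\sigma)^*\cN$ is constant on each $N_K$-orbit.
These orbits are affine spaces.
Hence they filter \eqref{trace} with pieces which are shifts of stalks of $\cN$, and so are torsion-free.
By Proposition \ref{clean} and the K\"unneth formula, all relevant orbits on $\cP_J\times\cP_{\sigma J}$ are clean over $E$.
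So $\cN\otimes E$ is the direct sum of the extensions by zero of its restrictions to these orbits, and our filtration splits over $E$.
We conclude by Lemma \ref{degenerate}.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
\label{finite proof}
We use induction on $|S|$, for all $q$ at once; the case $S=\emptyset$ is trivial.
We may assume that $\sG$ is adjoint.
If $\sG$ is a product over $\F_q$, then so is $X(\bs)$.
If $\sigma$ permutes $d>1$ simple factors cyclically, then concatenating Frobenius twists of the $d$ galleries identifies $X(\bs)$, up to universal homeomorphism, with a variety of the same kind for one factor and $\sigma^d$.
So we may assume that $W$ is irreducible.

We first show that $H^*(X(J,\bs))$ is torsion-free if $J$ is large.
This is a $\Gamma$-stable direct summand of $H^*(X(\bs'))$, where $\bs'$ is a reduced word for $w_J$ followed by $\bs$.
Indeed, the constant sheaf on $\sP_J/\sB$ is a summand of the pushforward from a Bott-Samelson resolution.
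Suppose that $M$ is a composition factor of the torsion submodule.
By Proposition \ref{restriction} and induction, the torsion has no invariants under the unipotent radical of any proper parabolic subgroup of $\Gamma$.
Taking such invariants is exact, so $M$ is cuspidal.
Also $eM=M$.
Choose $\mathbf K$ as in Corollary \ref{cuspidal}.
Since $P_{\mathbf K}\otimes_{\Lambda\Gamma}-$ is exact, $P_{\mathbf K}\otimes_{\Lambda\Gamma}H^*(X(J,\bs))$ has non-zero torsion.
This contradicts Proposition \ref{pairing}.

Now consider the $\sB$-equivariant complexes on $\cB$ whose stalks and costalks are free and lie in even degrees.
By the theory of parity sheaves \cite[\S2, \S4.1]{JMW14}, their split Grothendieck group is the Hecke algebra $\mathcal H$ over $\Z[t^{\pm2}]$, with parameter $t^2$ corresponding to the shift $[-2]$.
Such a complex can be pulled back along $\cB\to\sB\backslash\sG/\sB$, $g\mapsto\lambda(g)$.
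Let $H^i$ be the cohomology of the pullback.
Since torsion is additive in direct sums,
$$\sum_i\mathrm{length}(H^i_{\mathrm{tors}})\,t^i$$
defines a $\Z[t^{\pm2}]$-linear map $\vartheta\colon\mathcal H\to\Z[t^{\pm1}]$.
The pushforward from galleries of type $\mathbf J$ has class $h_{\mathbf J}=\prod_i\sum_{w\in W_{J_i}}T_w$, and for it $H^i=H^i(X(\mathbf J))$.
The elements $h_\bs$ span $\mathcal H$.
We obtain three properties.
\begin{itemize}
\item $\vartheta(hh')=\vartheta(h'\sigma(h))$, by \eqref{rotation}.
\item $\vartheta(h_\bs)=0$ if $\bs$ is a word in a $\sigma$-stable $I\subsetneq S$. Indeed, $X(\bs)$ is then a disjoint union of varieties for a proper Levi subgroup.
\item $\vartheta(h_Jh_\bs)=0$ if $J$ is large, by the previous paragraph.
\end{itemize}
Suppose that $\vartheta\ne0$.
Divide it by the largest possible power of $t-1$ and set $t=1$.
The result is a non-zero elliptic function which contradicts Proposition \ref{detect}.
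So $\vartheta=0$.
This applies to every $X(\bs)$, and also to the constant sheaf on a smooth Schubert variety.
\qed

\subsection{Proof of Theorem \ref{thmA}}
\label{affine proof}
We begin with (iii).
Let $P$ be a $\sigma_b$-stable standard parahoric subgroup.
The space $X(\bs,b)$ is the increasing union of the projective varieties $Z$ of Proposition \ref{restriction}, and the homology of $Z$ is computed by the dual of $R\Gamma(Z)$.
By that proposition and Theorem \ref{thmB}, the $(P^+)^{\sigma_b}$-invariants of $H_i(X(\bs,b))$ are torsion-free.
Every parahoric subgroup of $\J$ is conjugate to some $P^{\sigma_b}$.
So the torsion submodule has no non-zero vector fixed by the pro-$p$ radical of a parahoric subgroup.
It has depth zero by Lemma \ref{depth}, and hence it vanishes.

For (ii), we may assume that $X\neq\emptyset$, and we choose a reduced word $\bs$ for $w\tau^{-1}$.
The Demazure resolution of the Schubert variety is a birational map of smooth projective varieties.
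So the constant sheaf is an $\cI$-equivariant direct summand of its pushforward.
By proper base change, $H_i(X)$ is a direct summand of $H_i(X(\bs,b))$.

In case (i), the preimage $X'$ of $X_\mu(b)$ in $\cF l$ is of the form (ii).
Over a finite union of Schubert varieties in $G(L)/G(\cO)$, the Leray spectral sequence of the flag bundle $\cF l\to G(L)/G(\cO)$ lies in even degrees.
So it degenerates, and the Leray-Hirsch theorem holds integrally over every closed subvariety.
Hence pullback embeds $H_*(X_\mu(b))$ into $H_*(X')$, which is torsion-free.
\qed

\section{The cases of classical type}
\label{classical}
It remains to prove Proposition \ref{detect}.
Let $f\ne0$ be elliptic, and let $V$ be the reflection representation.
If $w\sigma$ fixes a non-zero vector of $V$, we may conjugate this vector into the dominant chamber.
Then $w$ lies in a proper $\sigma$-stable $W_I$, and so $f(w)=0$.

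Write $f(w)=\sum_\chi f_\chi\tilde\chi(w\sigma)$, where $\chi$ runs through the $\sigma$-stable irreducible characters and $\tilde\chi$ is an extension of $\chi$ to $W\rtimes\langle\sigma\rangle$.
The products $(1+s_1)\cdots(1+s_m)$ span $\C W$.
Moreover, $f$ vanishes on $c_J\C W$ if and only if $f_\chi=0$ for all $\chi$ in $\Ind_{W_J}^W1$.
So we need a large $J$ and a constituent $\chi$ of $\Ind_{W_J}^W1$ with $f_\chi\ne0$.

\subsection{The cases of $A_{n-1}$ and ${}^2A_{n-1}$}
If $\sigma$ is trivial, then $f$ is supported on the class of $n$-cycles, and we take $J=S$.

Otherwise $\sigma$ acts on $V$ as $-w_0$.
Then $w\mapsto f(ww_0)$ is a class function supported on permutations of odd order.
The characters $\chi^\nu$, for partitions $\nu$ with distinct parts, span the functions on these classes \cite[Corollary 12.3]{Jam78}.
So one of them has a non-zero coefficient in $f$.
Let $W_J$ be the Young subgroup of type $\nu$.
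Then $\Ind_{W_J}^W1$ contains $\chi^\nu$, and its other constituents dominate $\nu$.
The number $\omega(\chi^\nu)$ is the sum of the contents of $\nu$, which increases in the dominance order.
Since $\nu$ has distinct parts, each diagonal box has an arm at least as long as its leg.
Hence $\omega(\chi^\nu)\geq0$, and $J$ is large.

\subsection{The cases of $B_n$, $C_n$, $D_n$ and ${}^2D_n$}
Let $W_n$ be the group of signed permutations.
Regard $f$ as a function on $W\sigma\subseteq W_n$, and extend it by zero.
It is supported on elements with only negative cycles.
It is a class function on $W_n$, because such an element commutes with each of its cycles, and a negative cycle lies outside $W(D_n)$.

Under the characteristic map \cite[Chapter I, Appendix B]{Mac95}, the character $\chi^{\alpha,\beta}$ corresponds to $s_\alpha(x)s_\beta(y)$.
The function $f$ corresponds to a polynomial in the $p_r(x)-p_r(y)$, hence to a linear combination of supersymmetric Schur functions $s_\nu(x/y)$.
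Order monomials lexicographically with $x_1>y_1>x_2>y_2>\cdots$.
Let $(a_1,\dots,a_d\mid b_1,\dots,b_d)$ be the Frobenius coordinates of $\nu$.
The tableau formula for $s_\nu(x/y)$ holds for any ordering of the variables \cite[I.5, Example 23]{Mac95}, and shows that its leading monomial is $\prod_ix_i^{a_i+1}y_i^{b_i}$.
These monomials are distinct for distinct $\nu$.
The leading monomial of $s_\alpha(x)s_\beta(y)$ is $x^\alpha y^\beta$.
Therefore $f$ has a non-zero coefficient at some $\chi^{\alpha,\beta}$ with
$$\alpha_1>\dots>\alpha_d\geq1,\qquad\beta_1>\dots>\beta_d\geq0.$$

Put $\eta=1$ in types $B,C$ and $\eta=0$ in type $D$.
The sum of the reflections of $W$ acts on $\chi^{\alpha,\beta}$, for any pair of partitions, by
$$\omega(\alpha,\beta)=\sum_i\bigl(\alpha_i(\alpha_i-2i+1+\eta)+\beta_i(\beta_i-2i+1-\eta)\bigr).$$
For $1\le i\le d$, set $\alpha_i^0=d+1-i$ and make the following choices, with $\beta_0=0$.
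$$\begin{array}{l|c|c|c|c}
&\gamma_i&\beta^0_i&g_i&W_J\\ \hline
\text{(a) }\eta=0&\alpha_i+\beta_i&d-i&2d+2-4i&\prod_i\mathfrak S_{\gamma_i}\\
\text{(b) }\eta=1,\ \beta_d>0&\alpha_i+\beta_i&d+1-i&2d+3-4i&\prod_i\mathfrak S_{\gamma_i}\\
\text{(c) }\eta=1,\ \beta_d=0&\alpha_i+\beta_{i-1}&d-i&2d+4-4i&W_{\gamma_1}\times\prod_{i>1}\mathfrak S_{\gamma_i}
\end{array}$$
The character $\Ind_{W_J}^{W_n}1$ corresponds to $\prod_ih_{\gamma_i}(x,y)$, with the first factor replaced by $h_{\gamma_1}(x)$ in case (c).
By Pieri's rule, it contains $\chi^{\alpha,\beta}$.
It remains to show that $J$ is large.

Let $\chi^{\alpha',\beta'}$ be any constituent.
Form $\gamma'$ from $(\alpha',\beta')$ and $\gamma^0$ from $(\alpha^0,\beta^0)$ by the rule defining $\gamma$.
Pieri's rule gives $\gamma'_1+\dots+\gamma'_j\geq\gamma_1+\dots+\gamma_j$ for all $j$.
In particular, equality holds for $j=d$, and $\gamma'_i=0$ for $i>d$.
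We claim that
$$\omega(\alpha',\beta')-\omega(\alpha^0,\beta^0)\ \geq\ \sum_ig_i(\gamma'_i-\gamma_i^0)\ \geq\ \sum_ig_i(\gamma_i-\gamma^0_i)\ \geq\ 0.$$
For the first inequality, expand $\omega$ around $(\alpha^0,\beta^0)$.
The difference of the two sides is a sum of terms $u^2$ or $u^2\pm u$ with $u\in\Z$.
The second follows by partial summation, since $g_i$ decreases.
The third also follows by partial summation.
Indeed, $\alpha-\alpha^0$ and $\beta-\beta^0$ are weakly decreasing and non-negative, and $g_1+\dots+g_j\geq0$ for $j\le d$.
In case (c) we use in addition that $g_2+\dots+g_{j+1}=2j(d-1-j)\geq0$ for $j<d$.

Finally, $\omega(\alpha^0,\beta^0)$ equals $0$, $0$ and $d$ in the three cases.
So $\omega(\alpha',\beta')\geq0$, as required.

\section{The cases of exceptional type}
\label{exceptional}
We name characters as in \cite[\S13.2]{Car85}, and subsets of $S$ by their types.

\subsection{Large Subsets}
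\begin{lemm}
\label{table}
The subsets $J$ listed below are large.
Every $\chi\in\Irr W$ with $\omega(\chi)\geq0$ occurs in $\Ind_{W_J}^W1$ for one of them, except possibly those in the last column.
$$\begin{array}{c|l|l}
W&J&\text{possible exceptions}\\ \hline
G_2&A_1,\ \tilde A_1&\text{none}\\
D_4&3A_1,\ A_2&\text{none}\\
F_4&A_2+\tilde A_1,\ \tilde A_2+A_1,\ B_2&\phi'_{1,12},\ \phi''_{1,12}\\
E_6&2A_2+A_1,\ A_3+A_1&\wedge^3V\\
E_7&A_4+A_1,\ D_4+A_1,\ A_5',\ A_5'',\ D_5,\ A_6&\wedge^3V\\
E_8&A_4+A_3,\ A_5+A_1,\ D_5,\ A_6&\phi_{70,32},\ \phi_{168,24},\ \phi_{448,25},\\
&&\phi_{1134,20},\ \phi_{1400,20},\ \phi_{1680,22}
\end{array}$$
\end{lemm}
\begin{proof}
This is a statement about induction from parabolic subgroups, which is given by Pieri's rule for $D_4$ and is tabulated in \cite{Alv05} for the other types.
We indicate how to shorten the verification.

Let $a$ be Lusztig's $a$-function \cite[\S6.5]{GP00}.
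We have $\omega(\chi)=a(\chi\otimes\sgn)-a(\chi)$, and $a(\chi\otimes\sgn)\geq|w_J|$ if $\chi$ occurs in $\Ind_{W_J}^W1$.
By the list of $a$-values \cite[Appendix C]{GP00}, this gives $\omega(\chi)\geq0$ unless $J=A_4+A_1\subset E_7$ and $\chi=\phi_{105,15}$.

Next, $\Ind_{W_J}^W1$ is the cohomology of the Springer fiber of a regular unipotent element $u_J$ of the complex Levi subgroup of type $J$ \cite{AL82}.
So its constituents belong to unipotent classes whose closure contains $u_J$, and the character of the trivial local system on each such class occurs.
The Springer correspondence is listed in \cite[\S13.3]{Car85}.
The character $\phi_{105,15}$ belongs to the class $D_4$, which has smaller dimension than $A_4+A_1$, so it does not occur.
Thus all listed subsets are large.

The same remark accounts for all $\chi$ with $\omega(\chi)>0$ attached to trivial local systems.
The remaining characters with $\omega(\chi)>0$ have non-zero invariants under the following subgroups.
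\begin{itemize}
\item $F_4$: the two characters of degree $2$, under $B_2$.
\item $E_6$: $\phi_{15,5}=\wedge^2V$, under $A_3+A_1$.
\item $E_7$: $\phi_{21,6}$ and $\phi_{105,5}$ under $D_5$; $\phi_{15,7}$ under $A_6$; $\phi_{280,9}$ under $A_5'$; $\phi_{189,10}$ and $\phi_{336,11}$ under $A_4+A_1$.
\item $E_8$: each of the $18$ characters, under $D_5$ or $A_6$.
\end{itemize}
The characters with $\omega(\chi)=0$ form a single family, apart from $\phi_{2100,20}$ in $E_8$, which occurs for $J=D_5$.
The part of $\Ind_{W_J}^W1$ in this family is given by truncated induction \cite[Chapter 4]{Lus84}.
For the listed $J$, these parts contain all members outside the last column.
\end{proof}

\subsection{The Remaining Characters}
Suppose that Proposition \ref{detect} fails for $f$.
If $f(w)\ne0$, then $w\sigma$ has no eigenvalue $1$, so $\det(w\sigma)=(-1)^{|S|}$.
Hence $\sgn\cdot f=\pm f$, and the set of $\chi$ with $f_\chi\neq0$ is stable under tensoring with $\sgn$.
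By Lemma \ref{table}, it consists of exceptions and their sign twists.
We show that $f=0$ in each case.

For $G_2$ and ${}^3D_4$ there are no exceptions.
For $F_4$, the two characters are linear and take opposite values on a simple reflection $s$.
So $f(1)=f(s)=0$ gives $f=0$.
For $E_7$ the same argument applies, since $\wedge^3V$ and $\wedge^4V$ have equal degrees and take the values $5$ and $-5$ on $s$.
For $E_6$ and ${}^2E_6$, the character $\wedge^3V$ is its own sign twist, with values $20$ at $1$ and $4$ at $w_0$.
So $f(1)=0$ gives $f=0$.

For $E_8$, the six exceptions are their own sign twists.
Their values on Coxeter elements of five proper parabolic subgroups, and on the longest element of $W(D_4)$, are as follows \cite{Fra70}.
$$\begin{array}{l|rrrrr|r}
&2A_1&A_2&2A_2&4A_1&A_4&w_{D_4}\\ \hline
\phi_{70,32}&-10&10&4&6&0&6\\
\phi_{168,24}&8&-12&6&8&-2&40\\
\phi_{448,25}&-32&28&4&0&-2&0\\
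\phi_{1134,20}&-18&0&0&-18&-6&-18\\
\phi_{1400,20}&-40&20&8&24&0&-8\\
\phi_{1680,22}&-80&60&6&16&0&16
\end{array}$$
The function $f$ vanishes on all six elements.
The first five columns force it to be a multiple of $\phi_{168,24}-\phi_{448,25}-\phi_{1400,20}+\phi_{1680,22}$.
This function has value $64$ in the last column, so $f=0$.
Proposition \ref{detect} is proved, and with it Theorems \ref{thmA} and \ref{thmB}.

\end{document}
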